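\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^{n-1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{LB}{Lemma B}
\newtheorem*{TC}{Theorem C}
\numberwithin{equation}{section}

\begin{document}
\title[Fixed angle inverse scattering]{On the fixed angle inverse scattering problem in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every even dimension a compactly supported potential is determined by its scattering amplitude for a single incident direction. No smallness, symmetry or genericity is assumed, and in the plane the potential may be any bounded complex function. The general result of Rakesh and Salo requires two opposite directions. Our main tool is a unique continuation property for the powers of a non-local operator in time, whose use resembles the static arguments of Kenig, Pilod, Ponce and Vega \cite{KPPV}. It also gives generic global uniqueness, in even dimensions, for backscattering and for the joint recovery of the sound speed and the source in photoacoustic tomography.
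\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the fixed angle inverse scattering problem. The question is whether two compactly supported potentials $V_1,V_2$ in $\R^n$, $n\geq 2$, must coincide when their scattering amplitudes satisfy
\begin{equation}\label{1}
A_{V_1}(k,\omega,\theta)=A_{V_2}(k,\omega,\theta),\qquad k>0,\;\;\omega\in\Sp,
\end{equation}
for one incident direction $\theta\in\Sp$. We show that they must when $n$ is even.

Put $m=n/2-1$ and $\Sigma=\C\setminus(-i[0,\infty))$. For $k\in\Sigma$, with $-\pi/2<\arg k<3\pi/2$, let $R(k)$ be the convolution with the outgoing fundamental solution of $-\Delta-k^2$,
\begin{equation}\label{kernel}
R(k;x)=\frac i4\Big(\frac{k}{2\pi|x|}\Big)^{m}H^{(1)}_m(k|x|).
\end{equation}
Let $V$ be bounded and supported in a ball $B$. By the analytic Fredholm theorem, $(I+VR(k))^{-1}$ is a meromorphic family of operators on $L^2(B)$ for $k\in\Sigma$. Away from its poles we define
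\begin{equation}\label{amp}
\begin{aligned}
h&=(I+VR(k))^{-1}(Ve^{ik\theta\cdot x}),\\
u(\cdot,k,\theta)&=e^{ik\theta\cdot x}-R(k)h,\\
A_V(k,\omega,\theta)&=\int e^{-ik\omega\cdot x}h(x)\,dx.
\end{aligned}
\end{equation}
Then $h=Vu$ and $(-\Delta-k^2+V)u=0$. For $k>0$, $A_V$ is a non-zero multiple of the far field pattern of the scattered wave.

The data in \eqref{1} depend on $n$ variables, like the potential, so the problem is formally determined. Uniqueness is known when one potential is zero \cite{BaLiMo}, and for small potentials and generic pairs of potentials, see \cite{St}, \cite{BCLMRV}. The leading singularities of $V$ were recovered in \cite{Ru}. The strongest general result that we know of is due to Rakesh and Salo.

\begin{TA}[\cite{RaSa1}, \cite{RaSa2}]
Let $n\geq2$ and let $V_1,V_2\in C_c^\infty(\R^n)$ be real valued. If \eqref{1} holds both for $\theta$ and for $-\theta$, then $V_1=V_2$.
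\end{TA}

They also proved that one direction suffices under assumptions of reflection symmetry or of horizontal control. For variable metrics see \cite{OkRaSa}. A uniqueness theorem for one direction in $\R^3$ is asserted in \cite{Ra}, but the later papers \cite{RaSa1}, \cite{RaSa2} treat the problem as open.

Our main result removes the second direction in even dimensions.

\begin{theorem}\label{A1}
Let $n\geq 2$ be even, $m=n/2-1$ and $\theta\in\Sp$. Let $V_1,V_2\in W^{m,\infty}(\R^n)$ be complex valued and compactly supported. If
\begin{equation}\label{con1}
A_{V_1}(k,\omega,\theta)=A_{V_2}(k,\omega,\theta)
\end{equation}
for $(k,\omega)$ in a non-empty open subset of $(0,\infty)\times\Sp$, then $V_1=V_2$.
\end{theorem}

\begin{remark}
(i) For $n=2$ the theorem covers all bounded measurable potentials with compact support. In every even dimension, eigenvalues and resonances at zero energy are allowed.

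(ii) Theorem A is not used. We first show that the data for $\theta$ determine the data for $-\theta$. We then give a Fourier analytic proof of uniqueness from two directions, which applies to rough complex potentials.

(iii) We do not settle the problem in odd dimensions. Also, the proof uses analytic continuation in $k$ and gives no stability estimate.
\end{remark}

In the time domain, the late part of the signal on a small set is enough.

\begin{corollary}\label{A2}
Let $n,\theta,V_1,V_2$ be as in Theorem \ref{A1}, with the potentials supported in $B$, and let $0\neq g\in C_c^\infty(\R)$. Let $U_j$, $j=1,2$, solve
$$
(\partial_t^2-\Delta+V_j)U_j=0,\qquad U_j=g(t-\theta\cdot x)\quad\text{for }t\ll0.
$$
If $U_1=U_2$ in $\Theta\times(t_0,\infty)$ for some $t_0$ and some non-empty open set $\Theta\subset\R^n\setminus\overline B$, then $V_1=V_2$.
\end{corollary}

One step of our proof resembles the argument of Kenig, Pilod, Ponce and Vega \cite{KPPV} for non-local dispersive equations, see also \cite{KPV}. Where two solutions agree, all the local terms in the equation for their difference vanish, so the non-local term vanishes too. One then freezes the time and applies a uniqueness theorem for the non-local operator alone. This is the theorem of Ghosh, Salo and Uhlmann \cite{GhSaUh} on the fractional Laplacian or, for the Hilbert transform $\mathcal H$, the following classical fact.

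\begin{LB}
A function $f\in L^2(\R)$ such that $f$ and $\mathcal Hf$ both vanish on an interval is zero.
\end{LB}

The wave equation is local, but in even dimensions its solutions contain a non-local operator in time. Let $z(k)=\log(-ik)$, $k\in\Sigma$, be the principal branch. When $m$ is an integer, the series for $H^{(1)}_m$ gives
\begin{equation}\label{split}
R(k)=R(k,z(k)),\qquad\text{where}\quad R(k,z)=F(k)+zG(k).
\end{equation}
Here $F(k)$ and $G(k)$ are convolutions with locally integrable radial kernels. These kernels are \emph{entire and even} in $k$, and real for real $k$. The kernel of $G(k)$ is
\begin{equation}\label{G}
-(2\pi)^{-n}k^{n-2}\int_{\Sp}e^{ik\omega\cdot x}\,d\omega.
\end{equation}
With the convention $\widehat f(k)=\int e^{ikt}f(t)\,dt$, the function $z(k)$ is the symbol of $\mathcal L=\log\partial_t$. To the right of the support of $f$ one has $\mathcal Lf=-\pi\mathcal Hf$.

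The mechanism is already visible in the second Born term
$$
\int e^{-ik\omega\cdot x}\,VR(k)(Ve^{ik\theta\cdot x})\,dx.
$$
We freeze $\omega$ and $\theta$. By \eqref{split} this is the transform of a signal $f_0+\mathcal Lf_1$, where $f_0,f_1$ have compact support in time. Suppose that the signals of two potentials agree. For large $t$ the local terms vanish, so the Hilbert transforms of the two $f_1$ agree there. By Lemma B, after a mollification, the two $f_1$ coincide, and then so do the two $f_0$. Since $F$ and $G$ are even, reversing the time in $f_0$ and $f_1$, but not in $\mathcal L$, produces the signal for the directions $(-\omega,-\theta)$.

The full amplitude contains all the powers of $\mathcal L$, so we need a version of Lemma B for series in $\mathcal L$. Let $\mathcal A$ be the algebra of functions
\begin{equation}\label{class}
P(k,z)=\sum_{j=0}^Jz^jp_j(k,kz),
\end{equation}
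where the $p_j$ are holomorphic in a bidisc $\{|k|<\delta,\,|w|<\delta\}$. Such a function is defined in $\mathcal D_\delta=\{(k,z):|k|<\delta,\,|kz|<\delta\}$. We use the same notation for functions with values in a Banach space.

\begin{theorem}\label{C1}
Let $P\in\mathcal A$ be scalar, let $e$ be holomorphic in $|k|<\delta$, and let $c\in\C$. If $P(k,z(k)+c)=e(k)$ along a sequence $k\to0$ in $\Sigma$, then $P(k,z)=e(k)$ in $\mathcal D_\delta$.
\end{theorem}

\begin{remark}
(i) Take $P=z\widehat f(k)$ with $f$ compactly supported. If $\mathcal Hf$ vanishes for large $t$, then $\mathcal Lf$ has compact support, so its transform is entire and the theorem gives $f=0$. This is Lemma B for such $f$ and a half-line.

(ii) The proof of Theorem \ref{C1} is elementary. Expansions in $k$ and $\log k$ are standard in low energy scattering, see \cite{MuSt}, \cite{ChDa}. Related uniqueness results hold for the logarithmic Laplacian \cite{ChHaWe} and for sums of fractional powers \cite{FeLi}, \cite{LiLi}. For the fractional Calder\'on problem, unique continuation was shown in \cite{GRSU} to make one measurement sufficient.
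\end{remark}

Theorem \ref{C1} turns $\log k$ into an independent variable, and this has consequences for two other formally determined problems. Let $\mathcal X$ be the Fr\'echet space of real $C^\infty$ functions supported in the closed unit ball. A set is called residual if it contains a dense $G_\delta$ set.

The first problem is backscattering. Local uniqueness near generic potentials, uniqueness for generic pairs, and uniqueness under angular control were obtained, in various dimensions, in \cite{EsRa}, \cite{St} and \cite{RaUh}. In the next result the second potential need not be generic or close to the first.

\begin{theorem}\label{A3}
Let $n\geq2$ be even. There is a residual set of $V_1\in\mathcal X$ with the following property. If $V_2\in W^{m,\infty}(\R^n)$ is real and compactly supported, and
$$
A_{V_1}(k,-\theta,\theta)=A_{V_2}(k,-\theta,\theta),\qquad k>0,\;\;\theta\in\Sp,
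$$
then $V_1=V_2$.
\end{theorem}

The second problem comes from photoacoustic tomography \cite{KuKu}. One observes a single solution of
\begin{equation}\label{PAT}
(1+b(x))\partial_t^2u-\Delta u=0,\qquad u(\cdot,0)=f,\quad\partial_tu(\cdot,0)=0,
\end{equation}
and seeks both the sound speed $(1+b)^{-1/2}$ and the source $f$. Uniqueness is known under structural assumptions, such as radial symmetry or monotonicity, see \cite{FiHi}, \cite{LiUh}, \cite{KiUh}. Generic results on closed manifolds are in \cite{FeKr}.

\begin{theorem}\label{A4}
Let $n\geq2$ be even. For $b_1$ in a residual subset of $\{b\in\mathcal X:b>-1\}$, and $f_1$ in a residual subset of $\mathcal X$ depending on $b_1$, the following holds. Let $b_2>-1$ and $f_2$ be real functions in $C_c^\infty(\R^n)$, and let $u_j$ solve \eqref{PAT} with $(b_j,f_j)$. Let $B$ be a ball containing the supports of $b_j$ and $f_j$, $j=1,2$. If $u_1=u_2$ in $\Theta\times(t_0,\infty)$ for some $t_0$ and some non-empty open set $\Theta\subset\R^n\setminus\overline B$, then $b_1=b_2$ and $f_1=f_2$.
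\end{theorem}

\begin{remark}
We do not know whether genericity can be removed from Theorems \ref{A3} and \ref{A4}. No non-trapping condition is needed in Theorem \ref{A4}.
\end{remark}

In section 2 we prove Theorem \ref{C1} and the lemmas that we need. Section 3 has the proofs of the remaining results. Only Lemmas \ref{L1}--\ref{L4} are used for Theorem \ref{A1}. The genericity statements are verified in section 4.

\section{Preliminary estimates}

From now on $n$ is even, and $B$ is an open ball containing the supports of all the coefficients. Enlarging $B$ does not change the objects defined below, apart from extension by zero.

\begin{proof}[Proof of Theorem \ref{C1}]
Subtracting $e$, we may assume that $e=0$. Expanding each $p_j$ in \eqref{class} into homogeneous polynomials, we get
\begin{equation}\label{series}
P(k,z)=\sum_{i\geq0}k^iP_i(z)\quad\text{in }\mathcal D_\delta,
\end{equation}
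where each $P_i$ is a polynomial. Suppose that $P_N$ is the first one which is not zero. By Taylor's formula,
$$
|P(k,z)-k^NP_N(z)|\leq C|k|^{N+1}(1+|z|)^{N+1+J}\quad\text{in }\mathcal D_{\delta/2}.
$$
Take $z=z(k)+c$, with $k\to0$ along the given sequence. Then $|z|\to\infty$ and $|z|=O(|\log|k||)$, so $P_N(z)\to0$. This is impossible for a non-zero polynomial.
\end{proof}

We turn to high frequencies. For a polynomial $p$ put $\widetilde p=(\sum_\alpha|\partial^\alpha p|^2)^{1/2}$. We use the following form of \cite[Theorems 7.3.10 and 10.2.1]{Ho}.

\begin{TC}
For each non-zero complex polynomial $p$ of degree at most two, the operator $p(D)$, $D=-i\nabla$, has a fundamental solution $\Phi$ with the following property. For each $\chi\in C_c^\infty(\R^n)$ the Fourier transform of $\chi\Phi$ is bounded on $\R^n$ by $C_\chi/\widetilde p$, where $C_\chi$ does not depend on $p$.
\end{TC}

\begin{lemma}\label{L1}
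(i) For $\zeta\in\C^n$, $|\zeta|\geq1$, the operator $-\Delta-2i\zeta\cdot\nabla$ has a fundamental solution $\Phi_\zeta$ such that, for every ball $B'$,
\begin{equation}\label{est}
\|\Phi_\zeta*f\|_{L^2(B')}\leq C_{B,B'}|\zeta|^{-1}\|f\|_{L^2},\qquad f\in L^2(B).
\end{equation}

(ii) If $\zeta=k\theta$ with $\theta\in\Sp$, $\operatorname{Im}k\geq0$ and $|k|\geq1$, then \eqref{est} also holds for the fundamental solution $\Phi_\zeta(x)=e^{-ik\theta\cdot x}R(k;x)$.
\end{lemma}

\begin{proof}
(i) The symbol is $p(\eta)=(\eta+\zeta)\cdot(\eta+\zeta)-\zeta\cdot\zeta$, $\eta\in\R^n$. If $|\eta+\zeta|\geq|\zeta|/4$, then $|\nabla p|\geq|\zeta|/2$. Otherwise $|\operatorname{Im}\zeta|\leq|\zeta|/4$. In that case $|\zeta\cdot\zeta|\geq\frac78|\zeta|^2$, and so $|p|\geq|\zeta|^2/2$. Hence $\widetilde p\geq|\zeta|/2$ everywhere. Now apply Theorem C, with $\chi=1$ near $\overline{B'-B}$, and Plancherel's theorem.

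(ii) For real $k$ this is Agmon's estimate $\|R(k)\|_{L^2(B)\to L^2(B')}\leq C/|k|$, $|k|\geq1$, see \cite{Ag}. For $0\leq\arg w\leq\pi$ one has
$$
|H_m^{(1)}(w)|\leq Ce^{-\operatorname{Im}w}\big(|w|^{-1/2}+|w|^{-m-1/2}\big).
$$
Since $\theta\cdot x\leq|x|$, it follows that for $\operatorname{Im}k\geq0$, $k\neq0$,
$$
|\Phi_{k\theta}(x)|\leq C\big(|k|^{m-1/2}|x|^{-m-1/2}+|k|^{-1/2}|x|^{-2m-1/2}\big).
$$
The right side is locally integrable. Thus the operators $f\mapsto k\,\Phi_{k\theta}*f$, from $L^2(B)$ to $L^2(B')$, are holomorphic in the upper half-plane, continuous in its closure, and of polynomial growth. They are bounded on the real axis, so the Phragm\'en--Lindel\"of principle gives \eqref{est}.
\end{proof}

Let $\mathcal W$ be the Wiener algebra of functions $g(x)=\int\check g(\eta)e^{i\eta\cdot x}d\eta$, with norm $\|g\|_{\mathcal W}=\|\check g\|_{L^1}$.

\begin{lemma}\label{L2}
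Let $V\in W^{m,\infty}(\R^n)$ have compact support in $B$, let $\chi\in C_c^\infty(\R^n)$, and let $\Phi_\zeta$ be either family in Lemma \ref{L1}. For large $|\zeta|$ the equation
\begin{equation}\label{rem}
r=-\Phi_\zeta*(V(1+r))
\end{equation}
has a unique solution in $L^2_{loc}$. It belongs to $H^2_{loc}$, and $\|\chi r\|_{\mathcal W}\to0$ uniformly as $|\zeta|\to\infty$.
\end{lemma}

\begin{proof}
For $f\in L^2(B)$ the function $w=\Phi_\zeta*f$ solves $-\Delta w=f+2i\zeta\cdot\nabla w$. By Caccioppoli's inequality and \eqref{est}, $\|\nabla w\|_{L^2(B')}\leq C\|f\|_{L^2}$ for each ball $B'$. Hence $\|w\|_{H^2(B')}\leq C|\zeta|\,\|f\|_{L^2}$. Derivatives commute with convolutions. Therefore, for integers $s\geq0$ and $f\in H^s(\R^n)$ supported in $B$,
\begin{equation}\label{sob}
\|\chi(\Phi_\zeta*f)\|_{H^s}\leq C|\zeta|^{-1}\|f\|_{H^s},\qquad
\|\chi(\Phi_\zeta*f)\|_{H^{s+2}}\leq C|\zeta|\,\|f\|_{H^s}.
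\end{equation}
The first bound, with a cut-off equal to one on $B$, solves \eqref{rem} by a Neumann series both in $L^2(B)$ and in $H^m(B)$. It also gives $\|Vr\|_{H^m}=O(|\zeta|^{-1})$.

Split the integral defining $\|g\|_{\mathcal W}$ at $|\eta|=|\zeta|$. Since $n=2m+2$, the Cauchy--Schwarz inequality yields
$$
\|g\|_{\mathcal W}\leq C\big(|\zeta|\,\|g\|_{H^m}+|\zeta|^{-1}\|g\|_{H^{m+2}}\big).
$$
With \eqref{sob} we obtain, uniformly in $\zeta$,
\begin{equation}\label{wiener}
\|\chi(\Phi_\zeta*f)\|_{\mathcal W}\leq C\|f\|_{H^m}.
\end{equation}
For $f\in C_c^\infty(B)$ the left side tends to zero, by the first bound in \eqref{sob} with $s=n$. By density the same is true for $f=V$. We conclude by applying \eqref{wiener} to $f=Vr$.
\end{proof}

Next we consider low frequencies. On $L^2(B)$ the operators $F(k)$ and $G(k)$ are compact and entire in $k$. Set
$$
K(k,z)=I+VR(k,z).
$$
Where $K$ is invertible, set
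$$
T(k,z)=K(k,z)^{-1}V,\qquad a(k,z;\omega,\theta)=\int e^{-ik\omega\cdot x}\,T(k,z)(e^{ik\theta\cdot x})\,dx.
$$
Thus $A_V(k,\omega,\theta)=a(k,z(k);\omega,\theta)$. A subscript $j$ will refer to the potential $V_j$.

\begin{lemma}\label{L3}
Let $V\in L^\infty(B)$. There are $\delta>0$ and a scalar function $0\neq d\in\mathcal A$ such that, in $\mathcal D_\delta$, the operator $K$ is invertible exactly where $d\neq0$. At those points
\begin{equation}\label{inv}
K(k,z)^{-1}=Z_0(k,kz)+\frac{Z_1(k,z)}{d(k,z)},
\end{equation}
where $Z_0$ is holomorphic in the bidisc and $Z_1\in\mathcal A$ has bounded rank.
\end{lemma}

\begin{proof}
Write $G(k)=G(0)+kG_1(k)$. By \eqref{G}, $G(0)$ has rank at most one. Choose an operator $S$ of finite rank such that $I+VF(0)+S$ is invertible. Then
$$
Z_0(k,w)=\big(I+VF(k)+wVG_1(k)+S\big)^{-1}
$$
is holomorphic in a small bidisc, and $K=Z_0(k,kz)^{-1}+zVG(0)-S$.

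Factor $zVG(0)-S=\iota\,Y(z)$, where $\iota:\C^\nu\to L^2(B)$ is fixed and $Y$ is affine in $z$. Put $d=\det(I+YZ_0\iota)$. Then $K$ is invertible if and only if $d\neq0$, and in that case
$$
K^{-1}=Z_0-Z_0\iota\,(I+YZ_0\iota)^{-1}YZ_0.
$$
Cramer's rule gives \eqref{inv}. Finally, $d$ is not identically zero because $K(k,z(k))$ is invertible off a discrete subset of $\Sigma$.
\end{proof}

By Theorem \ref{C1}, any non-zero scalar $d\in\mathcal A$ satisfies, for each fixed $c$,
\begin{equation}\label{nonzero}
d(k,z(k)+c)\neq0\qquad\text{for all small }k\in\Sigma.
\end{equation}

\begin{lemma}\label{L4}
Let $V_1,V_2\in L^\infty(B)$ and fix $\omega,\theta\in\Sp$. Suppose that \eqref{con1} holds for $k$ in an interval. Then
\begin{equation}\label{free}
a_1(k,z;\omega,\theta)=a_2(k,z;\omega,\theta)
\end{equation}
at all the points of $\mathcal D_\delta$ where $K_1$ and $K_2$ are invertible, with $\delta$ independent of $\omega,\theta$. Moreover, as meromorphic functions in $\Sigma$,
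\begin{equation}\label{reverse}
A_{V_1}(k,-\omega,-\theta)=A_{V_2}(k,-\omega,-\theta).
\end{equation}
\end{lemma}

\begin{proof}
The identity \eqref{con1} extends to $\Sigma$ by analytic continuation. By Lemma \ref{L3}, $P=d_1d_2(a_1-a_2)$ belongs to $\mathcal A$, and $P(k,z(k))=0$ for small $k$. Theorem \ref{C1} gives $P=0$, which is \eqref{free}.

Since $F$ and $G$ are even, $K_j(-k,z)=K_j(k,z)$. Therefore
$$
a_j(-k,z;\omega,\theta)=a_j(k,z;-\omega,-\theta).
$$
For small $k>0$ the point $(-k,z(k))$ lies in $\mathcal D_\delta$, and both $K_j$ are invertible there by \eqref{nonzero}. At this point \eqref{free} reads as \eqref{reverse}. Analytic continuation completes the proof.
\end{proof}

The last two lemmas serve for the other results. For $k>0$ define $E=E(k):L^2(\Sp)\to L^2(B)$ and $M(k,z)$ by
$$
Eg(x)=\int_{\Sp}e^{ik\omega\cdot x}g(\omega)\,d\omega,\qquad M(k,z)=E^*T(k,z)E.
$$
The operator $E$ is injective and compact, and $M$ has kernel $a(k,z;\omega,\theta)$. If $V$ and $z$ are real, then $T$ is real and self-adjoint, so $M$ is self-adjoint.

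Fix $k>0$ and suppose that $K(z)=K(k,z)$ and $K(z_0)$ are invertible. By \eqref{G},
$$
K(z_0)^{-1}K(z)=I-sT(z_0)EE^*,\qquad s=(2\pi)^{-n}k^{n-2}(z-z_0).
$$
Hence $I-sM(z_0)$ is invertible, and
\begin{equation}\label{sheet}
\begin{aligned}
E^*K(z)^{-1}&=(I-sM(z_0))^{-1}E^*K(z_0)^{-1},\\
M(z)&=(I-sM(z_0))^{-1}M(z_0).
\end{aligned}
\end{equation}
Identities of this kind between the sheets of the logarithm are known in the theory of resonances, see \cite{ChHi}.

\begin{lemma}\label{L5}
Let $h=H/d$, where $H\in\mathcal A$ has values in $L^2(B)$ and $0\neq d\in\mathcal A$ is scalar. Let $\Theta\subset\R^n\setminus\overline B$ be open and non-empty. Suppose that for each $\varphi\in C_c^\infty(\Theta)$ the function $\langle R(k)h(k,z(k)),\varphi\rangle$ agrees, for small $k\in\Sigma$, with an entire function $e_\varphi(k)$. Then for small $k>0$
$$
R(k)h(k,z(k))=0\quad\text{outside }\overline B,
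$$
and $E^*h(k,z)=0$ whenever $(k,z)\in\mathcal D_\delta$ and $d(k,z)\neq0$.
\end{lemma}

\begin{proof}
Theorem \ref{C1} shows that $\langle R(k,z)H,\varphi\rangle-e_\varphi d$ vanishes identically. Fix a small $k>0$. Then $w=R(k,z)h(k,z)$ is independent of $z$ in $\Theta$. Outside $\overline B$ it solves the Helmholtz equation and is real analytic, so it is independent of $z$ there too.

Let $z_\pm=\log k\mp i\pi/2$, so that $d(k,z_\pm)\neq0$ by \eqref{nonzero}. The operators $R_\pm=R(k,z_\pm)$ are the outgoing and the incoming resolvents. As $|x|\to\infty$,
$$
R_\pm f(x)=c_\pm|x|^{(1-n)/2}e^{\pm ik|x|}\big((E^*f)(\pm x/|x|)+o(1)\big),\qquad c_\pm\neq0.
$$
Thus an identity $R_+f=R_-g$ outside $\overline B$ forces $E^*f=E^*g=0$. By Rellich's lemma both sides then vanish outside $\overline B$.

Taking $f=h(k,z_+)$ and $g=h(k,z_-)$, we get $w=0$ outside $\overline B$. For general $z$ write $R(k,z)=(1-\gamma)R_++\gamma R_-$, and take $f=(1-\gamma)h(k,z)$, $g=-\gamma h(k,z)$. This gives $E^*h(k,z)=E^*f-E^*g=0$.
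\end{proof}

Let $Y_1,Y_2,\dots$ be an orthonormal basis of spherical harmonics, of degrees $l_1\leq l_2\leq\cdots$. Let $H_i$ be the homogeneous harmonic polynomial that extends $Y_i$. By the Funk--Hecke formula,
\begin{equation}\label{FH}
E(k)Y_i=c_ik^{l_i}\big(H_i+O(k^2)\big),\qquad c_i\neq0.
\end{equation}
We call an operator $S$ on $L^2(B)$ \emph{non-degenerate} if, for every $l$, the form $\langle S\cdot,\cdot\rangle$ is non-degenerate on the harmonic polynomials of degree at most $l$.

\begin{lemma}\label{L6}
Let $S_1(k),S_2(k)$ be bounded operators on $L^2(B)$, self-adjoint for small $k>0$, and let $M_j=E^*S_jE$. Assume that:

(a) $S_1$ is holomorphic at $0$ and $S_1(0)$ is non-degenerate;

(b) near $0$, $S_2$ is the sum of a holomorphic family and a meromorphic family of bounded rank;

(c) along a sequence $k\downarrow0$, each non-zero eigenvalue of $M_1(k)$ is simple and is also an eigenvalue of $M_2(k)$, with the same eigenspace if it is simple for $M_2(k)$.

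Then $M_1(k)=M_2(k)$ for all small $k>0$.
\end{lemma}

\begin{proof}
Let $k$ belong to the sequence. List the non-zero eigenvalues of $M_2$ with multiplicity, and delete one copy of each non-zero eigenvalue of $M_1$. Let $\beta(k)$ be the largest modulus of the remaining ones, or zero if none remains. By (c), the spectral decompositions of $M_1$ and $M_2$ agree outside $[-\beta,\beta]$. Hence $\|M_1-M_2\|\leq2\beta$.

Denote by $s_i$ the singular values in decreasing order. A function orthogonal to $Y_1,\dots,Y_{i-1}$ is orthogonal to all the polynomials of degree less than $l_i$. Taylor's formula then gives $s_i(E)\leq C_ik^{l_i}$. By (b), there is an exponent $p$, independent of $N$, such that $\prod_{i\leq N}s_i(S_2)\leq C_Nk^{-p}$.

Fix $l$, and let $N$ be the number of indices with $l_i\leq l$. By (a) and \eqref{FH},
$$
\prod_{i\leq N}s_i(M_1)\geq\big|\det(\langle M_1Y_i,Y_j\rangle)_{i,j\leq N}\big|\geq c\,k^{2(l_1+\dots+l_N)}
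$$
for small $k$. We now use Horn's inequality $\prod_{i\leq N}s_i(XX')\leq\prod_{i\leq N}s_i(X)s_i(X')$, see \cite{Si}. It gives
$$
\beta\prod_{i\leq N}s_i(M_1)\leq\prod_{i\leq N+1}s_i(M_2)\leq C\,k^{2(l_1+\dots+l_N)+2(l+1)-p}.
$$
Thus $\|M_1-M_2\|=O(k^{2l+2-p})$ along the sequence, for every $l$. Since $M_1-M_2$ extends meromorphically to a neighborhood of $k=0$, it is zero.
\end{proof}

\section{Proof of Theorems \ref{A1}, \ref{A3}, \ref{A4} and Corollary \ref{A2}}

\begin{proof}[Proof of Theorem \ref{A1}]
After a rotation, $\theta=e_n$. By analyticity, \eqref{con1} holds for all $\omega\in\Sp$ and $k\in\Sigma$. By Lemma \ref{L4} it also holds with $-e_n$ in place of $e_n$.

Let $q=V_1-V_2$ and, with either sign,
$$
w=u_1(\cdot,k,\pm e_n)-u_2(\cdot,k,\pm e_n)\in H^2_{loc}(\R^n).
$$
For $k>0$ away from the poles, $w$ is outgoing and has zero far field pattern. By Rellich's lemma it vanishes outside $\overline B$. By analytic continuation this remains true for all $k\in\Sigma$ away from the poles. Since $(-\Delta-k^2+V_1)w=-qu_2$, integration by parts gives
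\begin{equation}\label{orth}
\int q(x)\,u_2(x,k,\pm e_n)\,v(x)\,dx=0
\end{equation}
for every $v\in H^2_{loc}(\R^n)$ with $(-\Delta-k^2+V_1)v=0$.

We shall insert in \eqref{orth} complex exponential solutions, as in \cite{SyUh}, and bound the Fourier transform of $q$ by a fraction of its own supremum. Estimates of this last type also appear in \cite{Ra}.

Let $\xi=(\eta',\lambda)$, with $\eta'\in\R^{n-1}$ and $\operatorname{Im}\lambda>0$. Put
$$
k=\frac{|\eta'|^2+\lambda^2}{2\lambda},\qquad\zeta=\xi-ke_n.
$$
Then $\zeta\cdot\zeta=k^2$. Since $|\lambda+i|\eta'||\geq|\lambda|$, we have
\begin{equation}\label{large}
|\zeta|\geq|k|\geq\tfrac12\big|\lambda-i|\eta'|\big|.
\end{equation}
Suppose that $|k|$ is large, and define
$$
\psi=\begin{cases}u_2(\cdot,k,e_n),&\operatorname{Im}k\geq0,\\ u_2(\cdot,-k,-e_n),&\operatorname{Im}k<0.\end{cases}
$$
This is the point where both directions are needed. In both cases the frequency lies in the closed upper half-plane. By Lemma \ref{L1} (ii) it is not a pole, and $\psi=e^{ikx_n}(1+r_2)$, where $r_2$ solves \eqref{rem} with $V=V_2$ and the second family of fundamental solutions.

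Let $r_1$ solve \eqref{rem} with $V=V_1$ and with the $\Phi_\zeta$ of Lemma \ref{L1} (i). Then $v=e^{i\zeta\cdot x}(1+r_1)$ solves $(-\Delta-k^2+V_1)v=0$. Take $\chi\in C_c^\infty$ equal to one on $B$, and put $\rho=(1+\chi r_1)(1+\chi r_2)-1$. The identity \eqref{orth} becomes
\begin{equation}\label{orth2}
\int q\,e^{i\xi\cdot x}(1+\rho)\,dx=0.
\end{equation}
By Lemma \ref{L2} and \eqref{large}, there is $\kappa>0$, independent of $\xi$, such that \eqref{orth2} holds with $\|\rho\|_{\mathcal W}\leq1/2$ whenever $|\lambda-i|\eta'||\geq\kappa$.

Assume that $q\neq0$, and let $\tau$ be the minimum of $x_n$ on its support. Define
$$
Q(\xi)=\int q(x)e^{i\xi\cdot(x-\tau e_n)}dx,
$$
and, for $\sigma\geq0$,
$$
\mu(\sigma)=\sup\{|Q(\eta',\lambda)|:\eta'\in\R^{n-1},\ \operatorname{Im}\lambda\geq\sigma\}.
$$
The function $\mu$ is non-increasing and bounded by $\|q\|_{L^1}$. By \eqref{orth2},
$$
Q(\xi)=-\int_{\R^n}\check\rho(\eta)\,e^{i\tau\eta_n}Q(\xi+\eta)\,d\eta.
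$$
Consequently
\begin{equation}\label{half}
|Q(\eta',\lambda)|\leq\tfrac12\,\mu(\operatorname{Im}\lambda)\qquad\text{if }\operatorname{Im}\lambda>0\text{ and }\big|\lambda-i|\eta'|\big|\geq\kappa.
\end{equation}

Let $\operatorname{Im}\lambda\geq\sigma>2\kappa$. If $\lambda$ lies in the disc excluded in \eqref{half}, then the boundary of that disc lies above the level $\sigma-2\kappa>0$. There we apply \eqref{half}, and we use the maximum principle for the entire function $Q(\eta',\cdot)$. In all cases $|Q(\eta',\lambda)|\leq\frac12\mu(\sigma-2\kappa)$. Therefore
$$
\mu(\sigma)\leq\tfrac12\,\mu(\sigma-2\kappa),\qquad\sigma>2\kappa,
$$
and so $\mu(\sigma)\leq Ce^{-\epsilon\sigma}$ for some $\epsilon>0$.

By the Paley--Wiener theorem, for each $\eta'$ the function $\int q(x',x_n)e^{i\eta'\cdot x'}dx'$ vanishes for almost every $x_n<\tau+\epsilon$. Hence $q=0$ in $\{x_n<\tau+\epsilon\}$, which contradicts the choice of $\tau$.
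\end{proof}

\begin{proof}[Proof of Corollary \ref{A2}]
The function $v_j=U_j-g(t-\theta\cdot x)$ vanishes for $t\ll0$ and solves
$$
(\partial_t^2-\Delta+V_j)v_j=-V_j\,g(t-\theta\cdot x).
$$
The energy estimate gives $\|v_j(t)\|_{L^2}\leq Ce^{Ct}$. For large $\operatorname{Im}k$ we can therefore transform in time, and we find $\widehat v_j=-\widehat g(k)R(k)h_j$, with $h_j$ as in \eqref{amp}.

For $\varphi\in C_c^\infty(\Theta)$ the function $\langle v_1-v_2,\varphi\rangle$ has compact support in $t$, so its transform is entire. By analytic continuation and Lemma \ref{L3}, the hypotheses of Lemma \ref{L5} hold for
$$
h(k,z)=\widehat g(k)\big(T_1(k,z)-T_2(k,z)\big)e^{ik\theta\cdot x}.
$$
Thus $\widehat g(k)(A_{V_1}-A_{V_2})(k,\cdot,\theta)=0$ for small $k>0$. The zeros of $\widehat g$ are isolated, so Theorem \ref{A1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A3}]
By Lemma \ref{L7} below, the following holds for $V_1$ in a residual subset of $\mathcal X$ and all integers $z_0$. The operator $T_1(0,z_0)$ is defined and non-degenerate, and for $k=1,\frac12,\frac13,\dots$ the operator $M_1(k,z_0)$ is defined and its non-zero eigenvalues are simple.

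Given $V_2$, we use \eqref{series} to choose an integer $z_0$ such that $d_2(\cdot,z_0)$ is not identically zero. By Lemma \ref{L3}, the families $S_j(k)=T_j(k,z_0)$ satisfy (a) and (b) of Lemma \ref{L6}.

To check (c), fix a small $k$ in the above sequence. Write $M_j=M_j(k,z_0)$ and $g_{j,\theta}=a_j(k,z_0;\cdot,\theta)$. By \eqref{sheet}, for $z$ near $z_0$,
$$
a_j(k,z;-\theta,\theta)=a_j(k,z_0;-\theta,\theta)+s\,\big\langle(I-sM_j)^{-1}g_{j,\theta},\,g_{j,-\theta}\big\rangle.
$$
By Lemma \ref{L4} the left side is the same for $j=1,2$. Expanding in $s$, we see that the spectral measures of $M_j$ for the pairs $(g_{j,\theta},g_{j,-\theta})$ have the same moments. They have compact support, so they are equal. Their atom at $t\neq0$ is $t^2\,\Pi_{j,t}(-\theta,\theta)$, where $\Pi_{j,t}$ is the kernel of the orthogonal projection onto $\ker(M_j-t)$. Hence
\begin{equation}\label{proj}
\Pi_{1,t}(-\theta,\theta)=\Pi_{2,t}(-\theta,\theta),\qquad t\neq0,\;\;\theta\in\Sp.
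\end{equation}

Since $T_j$ is real, $M_j$ commutes with the conjugation $g(\omega)\mapsto\overline{g(-\omega)}$. If $t\neq0$ is a simple eigenvalue of $M_j$, it has a unit eigenvector $\phi_j$ fixed by this conjugation, and
$$
\Pi_{j,t}(-\theta,\theta)=\overline{\phi_j(\theta)}^{\,2}.
$$
So \eqref{proj} shows that each non-zero eigenvalue of $M_1$ is an eigenvalue of $M_2$. If it is simple for $M_2$, then $\phi_1^2=\phi_2^2$. The $\phi_j$ lie in the range of $E^*$, so they are real analytic on the sphere, and $\phi_1=\pm\phi_2$. This proves (c).

Lemma \ref{L6} gives $M_1(k,z_0)=M_2(k,z_0)$ for small $k>0$. By \eqref{sheet} with $z=z(k)$, the amplitudes $A_{V_1}$ and $A_{V_2}$ agree for small $k>0$ and all directions. Theorem \ref{A1} gives $V_1=V_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A4}]
We use the notation of section 2 with $V_j=-k^2b_j$. By a Neumann series, $K_j^{-1}$ is a holomorphic function of $(k,kz)$ near the origin. Put
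$$
h_j(k,z)=K_j(k,z)^{-1}\big((1+b_j)f_j\big),\qquad S_j(k)=K_j(k,0)^{-1}b_j.
$$
Then $M_j=M_j(k,0)=-k^2E^*S_jE$, and $S_j(0)$ is the multiplication by $b_j$.

By Lemma \ref{L7}, for $b_1$ in a residual set $S_1(0)$ is non-degenerate and, for $k=1,\frac12,\frac13,\dots$, the non-zero eigenvalues of $M_1$ are simple. Let $\phi$ be an eigenvector for one of them. Then
\begin{equation}\label{functional}
\langle E^*h_1(k,0),\phi\rangle=\big\langle(1+b_1)f_1,\,(I+R(k,0)V_1)^{-1}E\phi\big\rangle.
\end{equation}
The function $(I+R(k,0)V_1)^{-1}E\phi$ cannot vanish on the unit ball, since otherwise $E\phi$ would vanish there. So \eqref{functional} is a non-zero continuous linear functional of $f_1\in\mathcal X$. We require $f_1$ to avoid the kernels of these countably many functionals, which is a residual condition.

For $\operatorname{Im}k>0$ let $\widehat u_j=\int_0^\infty e^{ikt}u_j\,dt$. It solves
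$$
(-\Delta-k^2-k^2b_j)\widehat u_j=-ik(1+b_j)f_j,
$$
so $\widehat u_j=-ikR(k)h_j(k,z(k))$ for small $k$. By hypothesis, $\langle\widehat u_1-\widehat u_2,\varphi\rangle$ is entire for $\varphi\in C_c^\infty(\Theta)$. We apply Lemma \ref{L5} to $k(h_1-h_2)$. Its first conclusion and analytic continuation in $k$ give
\begin{equation}\label{ext}
u_1=u_2\quad\text{outside }\overline B,\ \text{ for all }t.
\end{equation}
Its second conclusion is that $E^*h_1(k,z)=E^*h_2(k,z)$ for small $k>0$ and $z$ near $0$. Let $y$ be the common value at $z=0$. By \eqref{sheet},
$$
(I-sM_1)^{-1}y=(I-sM_2)^{-1}y\qquad\text{for small }s.
$$
Hence $M_1^Ny=M_2^Ny$ for all $N$. By the spectral theorem, the projections of $y$ onto $\ker(M_1-t)$ and $\ker(M_2-t)$ agree for every $t$. Let $k$ be small and in our sequence. Since \eqref{functional} is not zero, each eigenvector of $M_1$ with eigenvalue $t\neq0$ lies in $\ker(M_2-t)$. So Lemma \ref{L6} applies, and $E^*S_1E=E^*S_2E$ for small $k>0$.

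Letting $k\to0$ and using \eqref{FH}, we find that $\int(b_1-b_2)H_i\overline{H_j}\,dx=0$ for all $i,j$. We now argue as Calder\'on \cite{Ca}. Each $\xi\in\R^n$ is a sum $\zeta_1+\zeta_2$ with $\zeta_j\cdot\zeta_j=0$, and the Taylor polynomials of $e^{i\zeta_j\cdot x}$ are harmonic. Thus the Fourier transform of $b_1-b_2$ vanishes, and $b_1=b_2=b$.

Finally, $L=-(1+b)^{-1}\Delta$ is self-adjoint in $L^2((1+b)dx)$. Let $\mathcal Y$ be the closed subspace of those $f$ for which $\cos(t\sqrt L)f$ is supported in $\overline B$ for all $t$. By \eqref{ext}, $f_1-f_2\in\mathcal Y$. This subspace is invariant under each $\cos(t\sqrt L)$, and hence under
$$
(L+1)^{-1}=\int_0^\infty e^{-t}\cos(t\sqrt L)\,dt.
$$
This operator is compact on $\mathcal Y$. If $\mathcal Y\neq\{0\}$, then $L$ has an eigenfunction with compact support. That contradicts the unique continuation property for $\Delta$ plus a bounded potential. Thus $f_1=f_2$.
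\end{proof}

\section{Appendix}

We verify the genericity statements used in section 3. Part (iii) follows the classical argument for the generic simplicity of eigenvalues, see \cite{Al}. Here the operators act on $L^2$ of the unit ball.

\begin{lemma}\label{L7}
Fix $k\geq0$ and $z\in\R$.

(i) The set $\mathcal O$ of those $V\in\mathcal X$ for which $K(k,z)$ is invertible is open and dense.

(ii) For $V$ in a residual subset of $\mathcal O$, both $T(k,z)$ and the multiplication by $V$ are non-degenerate.

(iii) If $k>0$, then for $V$ in a residual subset of $\mathcal O$ the non-zero eigenvalues of $M(k,z)$ are simple.
\end{lemma}

\begin{proof}
Write $R=R(k,z)$. The condition in (i) is open, and so are those in (ii) for each fixed degree $l$. Take a small $V_*\in\mathcal X$ with $V_*\geq0$, $V_*\neq0$. For this potential $K$ is invertible, and both $V_*$ and
$$
T=V_*^{1/2}\big(I+V_*^{1/2}RV_*^{1/2}\big)^{-1}V_*^{1/2}
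$$
are positive definite on polynomials. Given $V\in\mathcal X$, consider the potentials $(1-t)V+tV_*$, $t\in\C$. By the analytic Fredholm theorem, $K^{-1}$ is meromorphic in $t$. The determinants of the two forms on the harmonic polynomials of degree at most $l$ are also meromorphic in $t$, and they do not vanish at $t=1$. Hence all these conditions hold for small real $t\neq0$. This proves (i) and (ii).

For (iii) fix $\epsilon>0$. The set of $V\in\mathcal O$ for which the eigenvalues of modulus at least $\epsilon$ are simple is open, and it suffices to show that it is dense. Given a point of $\mathcal O$, choose $0<\epsilon'<\epsilon$ such that $\pm\epsilon'$ are not eigenvalues of $M$ at that point. In any sufficiently small neighborhood, the total multiplicity of the eigenvalues of modulus greater than $\epsilon'$ is constant. Choose $V$ in that neighborhood for which the number of distinct such eigenvalues is largest. Then none of them splits under small perturbations of $V$.

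By first order perturbation theory, the derivative of $M$ in any direction $W\in\mathcal X$, compressed to one of these eigenspaces, is a multiple of the identity. The form of this derivative is
$$
(g,g')\mapsto\int W\psi_g\overline{\psi_{g'}}\,dx,\qquad\psi_g=(I+RV)^{-1}Eg.
$$
If the eigenspace contained two orthonormal vectors $g,g'$, we would get $|\psi_g|=|\psi_{g'}|$ and $\psi_g\overline{\psi_{g'}}=0$ in the unit ball. Then $\psi_g=0$, so $Eg=0$ and $g=0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 2} (1975), 151--218.

\bibitem{Al} J. H. Albert, \emph{Genericity of simple eigenvalues for elliptic PDE's}, Proc. Amer. Math. Soc. {\bf 48} (1975), 413--418.

\bibitem{BCLMRV} J. A. Barcel\'o, C. Castro, T. Luque, C. J. Mero\~no, A. Ruiz, and M. C. Vilela, \emph{Uniqueness for the inverse fixed angle scattering problem}, J. Inverse Ill-Posed Probl. {\bf 28} (2020), 465--470.

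\bibitem{BaLiMo} A. Bayliss, Y. Li, and C. S. Morawetz, \emph{Scattering by a potential using hyperbolic methods}, Math. Comp. {\bf 52} (1989), 321--338.

\bibitem{Ca} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem{ChHaWe} H. Chen, D. Hauer, and T. Weth, \emph{An extension problem for the logarithmic Laplacian}, preprint (2023).

\bibitem{ChDa} T. J. Christiansen and K. Datchev, \emph{Low energy resolvent expansions in dimension two}, preprint (2023).

\bibitem{ChHi} T. J. Christiansen and P. D. Hislop, \emph{Some remarks on resonances in even-dimensional Euclidean scattering}, Trans. Amer. Math. Soc. {\bf 368} (2016), 1361--1385.

\bibitem{EsRa} G. Eskin and J. Ralston, \emph{Inverse backscattering in two dimensions}, Comm. Math. Phys. {\bf 138} (1991), 451--486.

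\bibitem{FeKr} A. Feizmohammadi and K. Krupchyk, \emph{Inverse spectral problems with sparse data and applications to passive imaging on manifolds}, preprint (2025).

\bibitem{FeLi} A. Feizmohammadi and Y.-H. Lin, \emph{Entanglement principle for the fractional Laplacian with applications to inverse problems}, preprint (2024).

\bibitem{FiHi} D. Finch and K. S. Hickmann, \emph{Transmission eigenvalues and thermoacoustic tomography}, Inverse Problems {\bf 29} (2013), 104016.

\bibitem{GRSU} T. Ghosh, A. R\"uland, M. Salo, and G. Uhlmann, \emph{Uniqueness and reconstruction for the fractional Calder\'on problem with a single measurement}, J. Funct. Anal. {\bf 279} (2020), 108505.

\bibitem{GhSaUh} T. Ghosh, M. Salo, and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE {\bf 13} (2020), 455--475.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I, II}, Springer, Berlin, 1983.

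\bibitem{KPPV} C. E. Kenig, D. Pilod, G. Ponce, and L. Vega, \emph{On the unique continuation of solutions to non-local non-linear dispersive equations}, Comm. P.D.E. {\bf 45} (2020), 872--886.

\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega, \emph{Uniqueness properties of solutions to the Benjamin-Ono equation and related models}, J. Funct. Anal. {\bf 278} (2020), 108396.

\bibitem{KiUh} Y. Kian and G. Uhlmann, \emph{Determination of the sound speed and an initial source in photoacoustic tomography}, preprint (2023).

\bibitem{KuKu} P. Kuchment and L. Kunyansky, \emph{Mathematics of thermoacoustic tomography}, European J. Appl. Math. {\bf 19} (2008), 191--224.

\bibitem{LiLi} Y.-H. Lin and H. Liu, \emph{Sharp entanglement and decay thresholds for fractional elliptic operators}, preprint (2026), arXiv:2611.34585.

\bibitem{LiUh} H. Liu and G. Uhlmann, \emph{Determining both sound speed and internal source in thermo- and photo-acoustic tomography}, Inverse Problems {\bf 31} (2015), 105005.

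\bibitem{MuSt} J. M\"uller and A. Strohmaier, \emph{The theory of Hahn-meromorphic functions, a holomorphic Fredholm theorem, and its applications}, Anal. PDE {\bf 7} (2014), 745--770.

\bibitem{OkRaSa} L. Oksanen, Rakesh, and M. Salo, \emph{Rigidity in fixed angle inverse scattering for Riemannian metrics}, preprint (2024).

\bibitem{RaSa1} Rakesh and M. Salo, \emph{The fixed angle scattering problem and wave equation inverse problems with two measurements}, Inverse Problems {\bf 36} (2020), 035005.

\bibitem{RaSa2} Rakesh and M. Salo, \emph{Fixed angle inverse scattering for almost symmetric or controlled perturbations}, SIAM J. Math. Anal. {\bf 52} (2020), 5467--5499.

\bibitem{RaUh} Rakesh and G. Uhlmann, \emph{Uniqueness for the inverse backscattering problem for angularly controlled potentials}, Inverse Problems {\bf 30} (2014), 065005.

\bibitem{Ra} A. G. Ramm, \emph{Uniqueness of the solution to inverse scattering problem with scattering data at a fixed direction of the incident wave}, J. Math. Phys. {\bf 52} (2011), 123506.

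\bibitem{Ru} A. Ruiz, \emph{Recovery of the singularities of a potential from fixed angle scattering data}, Comm. P.D.E. {\bf 26} (2001), 1721--1738.

\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., Providence, 2005.

\bibitem{St} P. Stefanov, \emph{Generic uniqueness for two inverse problems in potential scattering}, Comm. P.D.E. {\bf 17} (1992), 55--68.

\bibitem{SyUh} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. (2) {\bf 125} (1987), 153--169.

\end{thebibliography}
\end{document}
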